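\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[framemethod=tikz]{mdframed}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\tr{\operatorname{tr}}
\def\la{\langle}
\def\ra{\rangle}
\def\Ot{\widetilde{\mathcal O}}

\title{\textbf{Minimizing Convex Polynomials with Few Hessians: Second-Order Implementation of\\ Tensor Methods of Every Order}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A third-order tensor step for convex minimization can be computed from one Hessian and a few gradients. A step of order $p\geq4$ requires the minimization of a general convex polynomial. We give a randomized method that minimizes any convex polynomial of fixed even degree $d$ in $n$ variables with $n^{o(1)}$ Hessians and $n^{\frac12-\frac1d+o(1)}$ gradients, up to factors logarithmic in the accuracy and the conditioning. A variant makes $n^{\frac{2(d-2)}{5d}+o(1)}$ oracle calls in total. Consequently, a convex function with Lipschitz $p$th derivative can be minimized with $n^{o(1)}\epsilon^{-2/(3p+1)}$ Hessians and at most $\sqrt n$ times as many gradients, again up to logarithms, without evaluating any higher derivative. The main tool is a bound for the Hessian of a convex polynomial at a Gaussian point. We also show that randomization and a power of $n$ are both necessary. On convex polynomials, deterministic second-order methods need $\Omega(n)$ calls and randomized ones need $\Omega(n^{\frac{d-3}{3d+2}})$. In particular, $k^{-5}$ is the best dimension-free rate of second-order methods, even for convex quartics.
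\end{abstract}

\section{Introduction}

\subsection{Motivation}

Let $f$ be convex with $L$-Lipschitz $p$th derivative, and let $R$ bound the initial distance to a minimizer. Optimal tensor methods reach accuracy $\epsilon$ after a number of steps of order
\begin{equation}
K_p=1+\left(LR^{p+1}/\epsilon\right)^{\frac{2}{3p+1}}
\label{eq:Kp}
\end{equation}
\cite{CHJJS,KG}, and lower bounds match this \cite{ASS,GKNS}. Each step minimizes a regularized Taylor polynomial, which is convex \cite{N1}. For $p=3$ the step needs only one Hessian and a few gradients \cite{N1,N2}, so second-order methods attain the rate $k^{-5}$ up to logarithms \cite{KAM}. Grapiglia and Nesterov \cite{GN} made the inner solver of the third-order step adaptive, and closed their paper with the subject of second-order implementations. These results rest on the fact that convexity controls the third derivative through the second. Nothing similar holds for the fourth derivative. For $p\geq4$, the methods of \cite{AN} use derivatives of order $2\lfloor p/2\rfloor$. For nonconvex problems, one order is removed in \cite{DG} and, when $p=3$, in \cite{HZ}. Is order three the last one that gradients and Hessians can deliver?

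The obstacle is the minimization of a general convex polynomial, a problem whose polynomial-time solvability was settled only recently \cite{SSW}. Cutting-plane methods need more than $n$ gradients \cite{JLSW}. The methods of \cite{N3} for quartics rely on a fourth-order condition number or on the quartic form itself. Iteration bounds sublinear in $n$ are known for sums of powers of linear forms \cite{AKPS,BUL,JLS}, but those methods use the linear forms explicitly.

We prove the following, with $\Ot$ hiding logarithms and a factor $n^{o(1)}$.
\begin{itemize}
\item Every convex polynomial of degree $d$ can be minimized to high accuracy with $\Ot(1)$ Hessians and $\Ot(n^{1/2-1/d})$ gradients (Theorem \ref{thm:basic}). It can also be minimized with $\Ot(n^{2(d-2)/(5d)})$ calls in total (Theorem \ref{thm:total}). For quartics this is $n^{1/5}$, the exponent previously obtained for $\ell_4$-regression.
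\item For every $p$, the bound (\ref{eq:Kp}) is attained with Hessians in place of $p$th derivatives: $\Ot(K_p)$ Hessians and $\Ot(\sqrt n\,K_p)$ gradients suffice (Theorem \ref{thm:p}).
\item Deterministic second-order methods need $\Omega(n)$ calls on convex polynomials. Randomized ones need $\Omega(n^{(d-3)/(3d+2)})$ calls, an exponent that tends to $1/3$ as $d$ grows (Theorem \ref{thm:low}).
\end{itemize}
Thus randomization gives a polynomial speedup for this class of smooth convex problems.

The method evaluates Hessians at random points in order to find a Euclidean norm adapted to the level set. This norm plays the role of the Lewis position in $\ell_p$-regression \cite{CP,JLS,LEW}. A sum of powers of linear forms has a Hessian whose concentration is easy to prove. For general convex polynomials we need a new inequality, Theorem \ref{thm:conc}. Its proof uses an It\^o argument of the kind familiar from stochastic localization \cite{ELD}. The potential function in Section 3 is the objective of Gaussian variational inference \cite{CB}. The outer scheme in Section 4 follows \cite{KG,MS}. The lower bound takes the chain function of \cite{ASS,N1} and hides it in Gaussian noise, as in spiked tensor models \cite{RM}.

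\subsection{Contents}

Section 2 states the problem and proves the inequality for random Hessians. Section 3 presents the basic method. Section 4 adds proximal acceleration and treats smoothness of arbitrary order. Section 5 contains the lower bounds.

\subsection{Notations}

We write $\|\cdot\|$ for the Euclidean norm and the induced operator norms, and $\|\cdot\|_F$ for the Frobenius norm. For an invertible matrix $B$, put $\|h\|_B=\|B^{-1}h\|$. For a symmetric matrix $S$, put $S[h]^2=\la Sh,h\ra$, and let $S_+$ be its positive part. The vector $\xi$ is standard Gaussian in $\R^n$, and $\ell=\ln(en)$.

The positive constants $C,c$ depend only on $d$ (or $p$) and may change from line to line. Numbered constants are fixed. The symbol $\Ot$ hides $\exp(C\ell^{2/3})=n^{o(1)}$ and a power, depending on $d$, of the logarithm $\Lambda$ specified in each theorem. Arithmetic is exact.

\section{Problem Statement and Auxiliary Results}

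Fix an even $d\geq4$. We consider the problem $\varphi^*=\min_{x\in\R^n}\varphi(x)$, where $\varphi$ is twice continuously differentiable and
\begin{equation}
\tfrac12\nabla^2P(x)\preceq\nabla^2\varphi(x)\preceq2\nabla^2P(x)\quad\text{for all }x,
\label{eq:class}
\end{equation}
for some \emph{unknown} convex polynomial $P$ of degree at most $d$. Convex polynomials satisfy (\ref{eq:class}), and so do the auxiliary problems of Section 4. We are given $x_0$, $R$ and $V$ such that
\begin{equation}
\varphi(x)\leq\varphi(x_0)\ \Longrightarrow\ \|x-x_0\|\leq R\ \Longrightarrow\ \varphi(x)-\varphi^*\leq V.
\label{eq:data}
\end{equation}
Let $x^*$ be a minimizer, and define
\[
\beta(x,h)=P(x+h)-P(x)-\la\nabla P(x),h\ra,\qquad b(h)=\beta(x^*,h).
\]
By (\ref{eq:class}), the Bregman distances of $\varphi$ and $P$ differ by a factor of at most two. In particular, $\frac12b(y-x^*)\leq\varphi(y)-\varphi^*\leq2b(y-x^*)$.

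We often use the equivalence of norms in finite dimension, in the following form. If a univariate polynomial of degree at most $d$ is nonnegative on a fixed interval, then its coefficients are bounded by $C$ times its integral over that interval against a fixed positive weight.

\begin{lemma}\label{lem:poly}
For all $x,y,h\in\R^n$ and $t\in\R$,
\begin{gather}
\nabla^2P(x)[h]^2\leq C\beta(x,h),\qquad \beta(x,th)\leq C(t^2+t^d)\beta(x,h),\label{eq:scale}\\
\beta(x,y+h)+\beta(x+y,h)\leq C\left(\beta(x,y)+\beta(x,h)\right).\label{eq:tri}
\end{gather}
In particular, $\beta(x+h,-h)\leq C\beta(x,h)$.
\end{lemma}

\begin{proof}
The polynomial $\pi(t)=\nabla^2P(x+th)[h]^2$ is nonnegative, and $\beta(x,h)=\int_0^1(1-t)\pi(t)dt$. Hence its coefficients are at most $C\beta(x,h)$ in absolute value, which gives (\ref{eq:scale}). By convexity, $\beta(x,y+h)\leq\frac12\beta(x,2y)+\frac12\beta(x,2h)$, and (\ref{eq:scale}) bounds the first term in (\ref{eq:tri}). For the second term, use
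\[
\beta(x+y,h)+\beta(x+y,-h)=\beta(x,y+h)+\beta(x,y-h)-2\beta(x,y).\qedhere
\]
\end{proof}

For a fixed center $x$ and a matrix $B\in\R^{n\times n}$, define
\[
F(B)=\E\,\beta(x,B\xi),\qquad H(B)=B^T\,\E\left[\nabla^2P(x+B\xi)\right]B.
\]
The function $F$ is a convex polynomial in $B$, and $F(BO)=F(B)$ for orthogonal $O$. Gaussian integration by parts gives
\begin{equation}
\frac{d}{dt}F(B(I+tX))\Big|_{t=0}=\tr(H(B)X).
\label{eq:stein}
\end{equation}

\begin{lemma}\label{lem:gauss}
Let $B$ be invertible, let $\Pi$ be an orthogonal projector, and put $H=H(B)$. There are constants $C_1\geq1$ and $c_1\in(0,1]$ such that
\begin{gather}
F(B)\leq\tr H\leq C_1F(B),\label{eq:trace}\\
F(B(I-\Pi/2))\leq F(B)-c_1\tr(\Pi H).\label{eq:gain}
\end{gather}
Moreover, if $X=\Pi X\Pi$ and $\|X\|\leq1$, then
\begin{equation}
\E\,\nabla^2P(x+B\xi)[BX\xi]^2\leq C\tr(\Pi H).
\label{eq:second}
\end{equation}
\end{lemma}

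\begin{proof}
After a change of variables, $B=I$. The polynomial $g(t)=F(I-\Pi+t\Pi)$ is even and convex, and $g'(1)=\tr(\Pi H)$ by (\ref{eq:stein}). Since $g'\geq0$ on $[0,1]$,
\[
g(1)-g(0)\leq g'(1)\leq C\left(g(1)-g(1/2)\right).
\]
This gives (\ref{eq:gain}) and, for $\Pi=I$, also (\ref{eq:trace}).

The operators $\Pi\pm X$ act on the range of $\Pi$ and have norm at most $2$. So they are convex combinations of operators $2O$, with $O$ orthogonal on that range. Convexity and invariance of $F$ yield $F(I\pm X)\leq g(2)$. The left side of (\ref{eq:second}) is the second derivative of $t\mapsto F(I+tX)$ at zero. Applying (\ref{eq:scale}) to this polynomial and then to $g$, we bound it by
\[
C\left(F(I+X)+F(I-X)-2F(I)\right)\leq C\left(g(2)-g(0)\right)\leq C\left(g(1)-g(0)\right)\leq Cg'(1).\qedhere
\]
\end{proof}

Put $P_s(y)=\E P(y+\sqrt s\,\xi)$. The next lemma bounds the third derivative of $P_s$ in the Frobenius norm, with only a logarithmic dependence on $n$.

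\begin{lemma}\label{lem:third}
For all $y$, all $s>0$ and all unit vectors $u$,
\[
\|D^3P_s(y)[u]\|_F^2\leq C\ell\,\|\nabla^2P_s(y)\|^2/s.
\]
\end{lemma}

\begin{proof}
Let $\lambda=\|\nabla^2P_s(y)\|$. Order the eigenvalues of $S=D^3P_s(y)[u]$ so that $|\sigma_1|\geq\dots\geq|\sigma_n|$. Let $\Pi$ project onto the first $m$ eigenvectors, and let $X=\Pi\,\mathrm{sign}(S)$. We integrate by parts, apply the Cauchy--Schwarz inequality to the positive semidefinite form $\nabla^2P$, and use (\ref{eq:second}) with center $y$ and $B=\sqrt sI$:
\[
s\sum_{j\leq m}|\sigma_j|=s\tr(XS)=\E\la\nabla^2P(y+\sqrt s\,\xi)u,\sqrt s\,X\xi\ra\leq\sqrt\lambda\,\sqrt{Cs\lambda m}.
\]
Thus $\sigma_m^2\leq C\lambda^2/(sm)$. It remains to sum over $m$.
\end{proof}

\begin{theorem}\label{thm:conc}
Let $P$ be a convex polynomial of degree at most $d$. For every $x$, every invertible $B$ and every even integer $q\geq\ell$,
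\[
\left(\E\,\|B^T\nabla^2P(x+B\xi)B\|^q\right)^{1/q}\leq Cq^{d-2}\,\|H(B)\|.
\]
\end{theorem}

\begin{proof}
We may take $B=I$. Let $W_t$ be a standard Brownian motion, and put $Y_t=\nabla^2P_{1-t}(x+W_t)\succeq0$. This is a martingale with $Y_0=H(I)$ and
\[
dY_t=\sum_iS_i\,dW^i_t,\qquad S_i=D^3P_{1-t}(x+W_t)[e_i].
\]
By symmetry of the third derivative, $(\sum_iS_i^2)[u]^2=\|D^3P_{1-t}(x+W_t)[u]\|_F^2$. Hence Lemma \ref{lem:third} gives $\sum_iS_i^2\preceq C\ell\|Y_t\|^2I$ for $t\leq1/2$.

For $Y\succeq0$ and symmetric $S$, diagonalizing $Y$ shows that $\tr(Y^jSY^{q-2-j}S)\leq\tr(Y^{q-2}S^2)$. So It\^o's formula and H\"older's inequality yield
\[
\frac{d}{dt}\E\tr Y_t^q\leq Cq^2\ell\;\E\left[\|Y_t\|^2\tr Y_t^{q-2}\right]\leq Cq^2\ell\,n^{2/q}\,\E\tr Y_t^q.
\]
All quantities here are polynomially bounded in $W_t$, hence integrable. Since $n^{1/q}\leq e$ and $\ell\leq q$, we obtain
\begin{equation}
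\left(\E\|Y_t\|^q\right)^{1/q}\leq C\|H(I)\|\qquad\text{for }0\leq t\leq q^{-2}.
\label{eq:short}
\end{equation}

We now extrapolate to $t=1$. With $\xi'$ an independent copy of $\xi$, let
\[
Z(\rho)=\E_{\xi'}\nabla^2P\big(x+\rho\xi+\sqrt{1-\rho^2}\,\xi'\big).
\]
Odd powers of $\sqrt{1-\rho^2}$ vanish in the expectation, so $Z$ is a polynomial in $\rho$ of degree at most $d-2$. Also, $Z(\rho)$ has the law of $Y_{\rho^2}$, and $Z(1)=\nabla^2P(x+\xi)$. Lagrange interpolation at $d-1$ equally spaced nodes of $[0,1/q]$ expresses $Z(1)$ with coefficients of size at most $Cq^{d-2}$. The claim follows from (\ref{eq:short}) and the triangle inequality.
\end{proof}

Our methods access $H(B)$ through the estimate
\begin{equation}
\hat H=\frac1N\sum_{i=1}^NB^T\nabla^2\varphi(x+B\xi_i)B,
\label{eq:est}
\end{equation}
with independent standard Gaussian $\xi_i$. Its mean $\bar H$ satisfies $\frac12H(B)\preceq\bar H\preceq2H(B)$.

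\begin{corollary}\label{cor:est}
For even $q\geq\ell$, with probability at least $1-e^{-q}$ we have $\|\hat H-\bar H\|\leq Cq^d\|H(B)\|/\sqrt N$.
\end{corollary}

\begin{proof}
For symmetric matrices $Y_i$ and independent random signs, the noncommutative Khintchine inequality (see \cite{TRO}) gives
\[
\Big(\E\Big\|\sum_i\pm Y_i\Big\|^q\Big)^{1/q}\leq\sqrt q\,n^{1/q}\Big(\sum_i\|Y_i\|^2\Big)^{1/2}.
\]
By symmetrization, (\ref{eq:class}) and Theorem \ref{thm:conc}, the $L_q$ norm of $\|\hat H-\bar H\|$ is at most $Cq^{d-3/2}\|H(B)\|/\sqrt N$. Apply Markov's inequality.
\end{proof}

\section{Basic Randomized Method}

We shall shrink the Gaussian distribution along the directions in which $H(B)$ is large. Two difficulties arise. An estimate resolves only the eigenvalues that are not much smaller than $\|H(B)\|$. Also, shrinking in some directions can increase $H(B)$ in others. We handle both with the quantities
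\[
\Psi_\theta(B)=F(B)-\theta\ln|\det B|,\qquad E_\theta(B)=\tr\left(H(B)-\theta I\right)_+ .
\]
Put $\Gamma=32/c_1$.

\begin{lemma}\label{lem:step}
Let $\theta>0$ and let $B$ be invertible.
\begin{itemize}
\item[(a)] If $Y$ is invertible and $\|Y\|\leq1$, then $\Psi_\theta(BY)\geq\Psi_\theta(B)-E_\theta(B)$.
\item[(b)] Suppose that $\|\hat H-\bar H\|\leq\theta$. Let $\Pi$ be the spectral projector of $\hat H$ for the eigenvalues above $\Gamma\theta/4$, and put $\mu=\tr(\Pi\hat H)$. Then $E_{\Gamma\theta}(B)\leq2\mu$, and
\[
\Psi_{\theta'}(B(I-\Pi/2))\leq\Psi_{\theta'}(B)-c_1\mu/8\qquad\text{for all }\theta'\in(0,\theta].
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) By polar decomposition we may assume $0\prec Y\preceq I$. Convexity and (\ref{eq:stein}) give $F(BY)\geq F(B)-\tr(H(B)(I-Y))$. Also $-\ln\det Y\geq\tr(I-Y)$. Therefore
\[
\Psi_\theta(B)-\Psi_\theta(BY)\leq\tr\left((H(B)-\theta I)(I-Y)\right)\leq E_\theta(B).
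\]

(b) The first claim follows from $H(B)\preceq2\hat H+2\theta I\preceq2\Pi\hat H\Pi+\Gamma\theta I$. The rank $m$ of $\Pi$ is at most $4\mu/(\Gamma\theta)$, so $\tr(\Pi H(B))\geq\frac12(\mu-\theta m)\geq\mu/4$. By (\ref{eq:gain}), $\Psi_{\theta'}$ decreases by at least $c_1\mu/4-\theta m\ln2\geq c_1\mu/8$.
\end{proof}

The following recursive procedure modifies $B$ in place. It has parameters $M>0$, $\kappa\geq1$, positive integers $s$ and $N$, and $Q=\Gamma^s$.

\begin{mdframed}
\noindent\textbf{Algorithm 1: Shrink$(\theta)$}\\[0.1cm]
\textbf{Step 0.} If $\theta\geq M$, return. Otherwise set $j:=0$.\\[0.1cm]
\textbf{Step 1.} Call Shrink$(Q\theta)$.\\[0.1cm]
\textbf{Step 2.} Compute $\hat H$ by (\ref{eq:est}) with fresh samples. Let $\Pi$ be its spectral projector for the eigenvalues above $\Gamma^{j+1}\theta/4$, and put $\mu=\tr(\Pi\hat H)$.\\[0.1cm]
\textbf{Step 3.} If $2\mu>M\kappa^{-j-1}$, set $B:=B(I-\Pi/2)$. Otherwise set $j:=j+1$.\\[0.1cm]
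\textbf{Step 4.} If $j=s$, return. Otherwise go to Step 1.
\end{mdframed}

We call $\theta_j=\Gamma^j\theta$ the \emph{level} of the estimate in Step 2, and of the update of $B$ that may follow it. Given $T\geq1$, an estimate of level $\theta'$ is \emph{bad} if
\[
\|H(B)\|\leq2Q^2\theta'\qquad\text{and}\qquad\|\hat H-\bar H\|>\theta'/T.
\]
By Corollary \ref{cor:est}, with $N=\lceil Cq^{2d}Q^4T^2\rceil$ each estimate is bad with conditional probability at most $e^{-q}$.

\begin{lemma}\label{lem:shrink}
Suppose that $C_1F(B)\leq M\leq\kappa^s\theta$ when Shrink$(\theta)$ is called, and that no estimate is bad. Then every estimate has error at most its level divided by $T$, and on return $\|H(B)\|\leq2Q\theta$. The number of estimates is at most $(Cs\kappa)^m$, where $m$ is the least nonnegative integer with $Q^m\theta\geq M$.
\end{lemma}

\begin{proof}
By (\ref{eq:gain}), $F(B)$ never increases, so $\tr H(B)\leq M$ throughout. We use induction on $m$. The case $m=0$ is clear. For $m\geq1$, the induction hypothesis gives $\|H(B)\|\leq2Q^2\theta$ after Step 1. So the estimate in Step 2 has the stated accuracy.

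Call stage $j$ the period during which the counter equals $j$. At its beginning,
\begin{equation}
E_{\theta_j}(B)\leq M\kappa^{-j}.
\label{eq:stage}
\end{equation}
For $j=0$ this follows from $\tr H(B)\leq M$. For $1\leq j\leq s$ it follows from the test in Step 3 and Lemma \ref{lem:step}(b).

Every update of $B$ in stage $j$, including those inside recursive calls, has level at least $\theta_j$. By Lemma \ref{lem:step}(b), none of them increases $\Psi_{\theta_j}$. Each update in Step 3 of the present call decreases it by more than $c_1M\kappa^{-j-1}/16$. By Lemma \ref{lem:step}(a) and (\ref{eq:stage}), the total decrease is at most $M\kappa^{-j}$. Hence Steps 1--3 are executed at most $16\kappa/c_1+1$ times per stage, which proves the count. Finally, (\ref{eq:stage}) with $j=s$ gives $\|H(B)\|\leq Q\theta+M\kappa^{-s}\leq2Q\theta$.
\end{proof}

From now on, $s=\lceil\ell^{2/3}\rceil$ and $\kappa=(4C_1nQ)^{1/s}$. Put $r=n^{1/d}$. The constants $C_0,C_2$ and the radius $\mathcal R$ in the next algorithm are specified in the analysis.

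\begin{mdframed}
\noindent\textbf{Algorithm 2}\\[0.1cm]
\textbf{Step 0.} Set $x:=x_0$ and $\Delta:=V$.\\[0.1cm]
\textbf{Step 1.} Set $B:=Rn^{-1/2}I$ and $\eta:=C_0V/n$.\\[0.1cm]
\textbf{Step 1.1.} Call Shrink$(\eta/(4Q))$ with center $x$ and $M=C_1n\eta$. Set $\eta:=\eta/2$. If $n\eta>\Delta$, repeat Step 1.1.\\[0.1cm]
\textbf{Step 2.} Starting from $x$, make $\lceil2\sqrt{C_2}\,\mathcal R/r\rceil$ iterations of the fast gradient method \cite{BT} in the norm $\|\cdot\|_B$, with Lipschitz parameter $C_2\Delta/r^2$. Let $x^+$ be the result.\\[0.1cm]
\textbf{Step 3.} If $\varphi(x^+)<\varphi(x)$, set $x:=x^+$. Set $\Delta:=\Delta/2$. If $\Delta\leq\epsilon$, stop. Otherwise go to Step 1.
\end{mdframed}

In Step 1.1 we have $M/\theta=4C_1nQ=\kappa^s$. Thus $m\leq C\ell^{1/3}$ in Lemma \ref{lem:shrink}, and $\ln(Cs\kappa)\leq C\ell^{1/3}$. For $\epsilon<V$, one execution of Step 1 therefore computes at most
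\[
T=\lceil\log_2(2C_0V/\epsilon)\rceil\exp(C\ell^{2/3})
\]
estimates. We use this $T$ in the definition of a bad estimate.

\begin{lemma}\label{lem:round}
Suppose that $\varphi(x)\leq\varphi(x_0)$, that $\varphi(x)-\varphi^*\leq\Delta$, and that no estimate is bad. Then the matrix $B$ produced by Step 1 satisfies
\begin{gather}
\|x-x^*\|_B\leq\mathcal R:=(CTQn)^{1/2},\label{eq:outer}\\
b(h)\leq C\Delta\quad\text{whenever }\|h\|_B\leq r.\label{eq:inner}
\end{gather}
\end{lemma}

\begin{proof}
By (\ref{eq:data}) and Lemma \ref{lem:poly}, we have $b(h)\leq CV$ for $\|h\|\leq R$. Hence $\beta(x,h)\leq CV(1+\|h\|^d/R^d)$ for all $h$. So, for a suitable $C_0\geq2$, initially $F(B)\leq n\eta$. By Lemma \ref{lem:shrink} and (\ref{eq:trace}), each execution of Step 1.1 ends with $\|H(B)\|\leq\eta$ and $F(B)\leq n\eta$ for the new value of $\eta$. At the end of Step 1,
\begin{equation}
\|H(B)\|\leq\Delta/n,\qquad F(B)\leq\Delta.
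\label{eq:final}
\end{equation}

Put $h^*=x^*-x$ and $w=B^{-1}h^*$. Then $\beta(x,h^*)\leq Cb(-h^*)\leq C\Delta$, and initially $\|w\|^2\leq4n$. An update of level $\theta\geq\eta/(4Q)$ adds $3\|\Pi w\|^2$ to $\|w\|^2$. Since $\hat H\succeq0$,
\[
\tfrac14\Gamma\theta\|\Pi w\|^2\leq\hat H[w]^2\leq\bar H[w]^2+\theta\|w\|^2/T.
\]
During Step 1.1 we have $\Delta<n\eta$, so Lemma \ref{lem:poly} gives
\[
\bar H[w]^2\leq2\,\E\,\nabla^2P(x+B\xi)[h^*]^2\leq C\left(F(B)+\beta(x,h^*)\right)\leq Cn\eta.
\]
Thus an update replaces $\|w\|^2$ by at most $(1+1/T)\|w\|^2+CQn$. There are at most $T$ updates, and (\ref{eq:outer}) follows.

To prove (\ref{eq:inner}), change variables so that $B=I$. Let $u$ be a unit vector, and write $\xi=\xi_\perp+\zeta u$ with $\xi_\perp\perp u$. The polynomial $\pi(t)=\E\,\nabla^2P(x+\xi_\perp+tu)[u]^2$ is nonnegative, and $\E\,\pi(\zeta)\leq\Delta/n$ by (\ref{eq:final}). Hence its coefficients are at most $C\Delta/n$ in absolute value, and
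\[
\E\,\beta(x+\xi,u)=\int_0^1(1-t)\,\E\,\pi(\zeta+t)\,dt\leq C\Delta/n.
\]
For $|t|\leq r$, Lemma \ref{lem:poly} with base point $x+\xi$ now gives
\[
\beta(x,tu)\leq C\,\E\left[\beta(x+\xi,-\xi)+\beta(x+\xi,tu)\right]\leq C\left(F(B)+r^d\Delta/n\right)\leq C\Delta.
\]
Finally, $b(tu)\leq C(\beta(x,h^*)+\beta(x,tu))\leq C\Delta$.
\end{proof}

Let us record a consequence of (\ref{eq:inner}) and Lemma \ref{lem:poly}. If $b(y-x^*)\leq C\Delta$ and $\|h\|_B\leq r$, then, with a larger $C$,
\begin{equation}
b(y+h-x^*)\leq C\Delta,\qquad\beta(y,h)\leq\frac{C\Delta}{r^2}\|h\|_B^2,\qquad\|B^T\nabla\varphi(y)\|\leq\frac{C\Delta}{r}.
\label{eq:local}
\end{equation}
The last inequality follows from the first, because $\la\nabla\varphi(y),h\ra\leq\varphi(y+h)-\varphi^*$.

\begin{theorem}\label{thm:basic}
Suppose that (\ref{eq:class}) and (\ref{eq:data}) hold. Let $\epsilon\in(0,V)$, $\alpha\in(0,1)$ and $\Lambda=\ln(2+nV/(\epsilon\alpha))$. With probability at least $1-\alpha$, Algorithm 2 returns $x$ with $\varphi(x)-\varphi^*\leq\epsilon$, using
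\[
\Ot(1)\ \text{Hessians}\qquad\text{and}\qquad\Ot\big(n^{\frac12-\frac1d}\big)\ \text{gradients and function values}.
\]
\end{theorem}

\begin{proof}
Take an even $q$ of order $C\Lambda$. With probability at least $1-\alpha$, none of the first $T\lceil\log_2(V/\epsilon)\rceil$ estimates is bad. Since $T$, $Q$ and $N$ are $\Ot(1)$ and $\mathcal R=\Ot(\sqrt n)$, it suffices to prove that Step 2 gives $\varphi(x^+)-\varphi^*\leq\Delta/2$.

Put $\mathcal L=C_2\Delta/r^2$. The fast gradient method starts from $w_{-1}=w_0=x$ and computes
\[
y_k=w_k+\tau_k(w_k-w_{k-1}),\qquad w_{k+1}=y_k-BB^T\nabla\varphi(y_k)/\mathcal L,
\]
with $\tau_k\in[0,1]$. Suppose that $\varphi(w_k)$ and $\varphi(w_{k-1})$ are at most $\varphi(x)$. Then $b(y_k-x^*)\leq C\Delta$ by Lemma \ref{lem:poly}. For $C_2$ large enough, (\ref{eq:local}) shows that $\|w_{k+1}-y_k\|_B\leq r$ and that
\[
\varphi(w_{k+1})\leq\varphi(y_k)+\la\nabla\varphi(y_k),w_{k+1}-y_k\ra+\tfrac{\mathcal L}2\|w_{k+1}-y_k\|_B^2.
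\]
Together with convexity, this gives, for every $u$,
\begin{equation}
\varphi(w_{k+1})+\tfrac{\mathcal L}2\|w_{k+1}-u\|_B^2\leq\varphi(u)+\tfrac{\mathcal L}2\|y_k-u\|_B^2.
\label{eq:fgm}
\end{equation}
With $u=w_k$ we see that $\varphi(w_k)+\frac{\mathcal L}2\|w_k-w_{k-1}\|_B^2$ does not increase. Hence $\varphi(w_{k+1})\leq\varphi(x)$, and (\ref{eq:fgm}) holds for all $k$ by induction. The proof of \cite[Theorem 4.4]{BT} uses only (\ref{eq:fgm}) and yields $\varphi(w_k)-\varphi^*\leq2\mathcal L\mathcal R^2/(k+1)^2$. This is at most $\Delta/2$ at the end of Step 2.
\end{proof}

\begin{remark}
The linear algebra consists of $\Ot(1)$ matrix products and eigenvalue decompositions, plus $\mathcal O(n^2)$ operations per gradient. So it costs as much as $\Ot(1)$ Newton steps. For a polynomial given by $m$ monomials, the total work is $\Ot(n^3+n^{1/2-1/d}m)$, while cutting planes \cite{JLSW} give $\Ot(n^3+nm)$.
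\end{remark}

\section{Accelerated Methods of Arbitrary Order}

Let $f$ be convex and differentiable, with minimizer $x^*$ and minimum $f^*$. The following scheme is an accelerated proximal-point method with prescribed parameters, as in \cite{KG}. Its proximal steps are computed by an inner loop with a regularizer of degree $d$.

\begin{mdframed}
\noindent\textbf{Algorithm 3}\\[0.1cm]
\textbf{Step 0.} Choose $x_0$, numbers $0\leq A_0<\dots<A_K$, radii $\rho_k>0$ and $\delta>0$. Put $\gamma_k=1-A_{k-1}/A_k$ and $\lambda_k=1/(A_k\gamma_k^2)$. Set $v_0=x_0$ and $k:=1$.\\[0.1cm]
\textbf{Step 1.} Set $z_k=(1-\gamma_k)x_{k-1}+\gamma_kv_{k-1}$, $y_0=z_k$ and $j:=0$.\\[0.1cm]
\textbf{Step 1.1.} Find $y_{j+1}$ within distance $\delta/100$ of the minimizer of
\begin{equation}
\varphi_j(y)=f(y)+\frac{\lambda_k}2\|y-z_k\|^2+\frac{\lambda_k}{d\rho_k^{d-2}}\|y-y_j\|^d.
\label{eq:aux}
\end{equation}
\textbf{Step 1.2.} If $\|y_{j+1}-y_j\|>\delta/4$, set $j:=j+1$ and go to Step 1.1.\\[0.1cm]
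\textbf{Step 2.} Set $x_k=y_{j+1}$ and $v_k=v_{k-1}+(x_k-z_k)/\gamma_k$. If $k=K$, stop. Otherwise set $k:=k+1$ and go to Step 1.
\end{mdframed}

Let $\hat x_k$ be the minimizer of $\psi_k(y)=f(y)+\frac{\lambda_k}2\|y-z_k\|^2$.

\begin{lemma}\label{lem:acc}
Suppose that $D^2\geq\|x_0-x^*\|^2+2A_0(f(x_0)-f^*)$, and that
\[
\gamma_k\geq1/K,\qquad\rho_k\geq DK^{-3/2},\qquad\delta\leq D/(4K^3).
\]
Then $\|x_k-\hat x_k\|\leq\delta$ and $f(\hat x_k)-f^*\leq2D^2/A_k$ for all $k\geq1$. All points $y_j$ lie within $5D$ of $x^*$. The total number of auxiliary problems (\ref{eq:aux}) is at most
\[
8D^2\max_k(\gamma_k/\rho_k)^2+CK\ln(D/\delta).
\]
\end{lemma}

\begin{proof}
We argue by induction on $k$, with $\hat x_0=\hat v_0=x_0$. Define $v'_{k-1}$ and $\hat v_k$ by
\[
z_k=(1-\gamma_k)\hat x_{k-1}+\gamma_kv'_{k-1},\qquad\hat v_k=v'_{k-1}+(\hat x_k-z_k)/\gamma_k.
\]
The accuracy of the earlier steps gives $\|v'_{k-1}-v_{k-1}\|\leq K\delta$ and $\|\hat v_{k-1}-v_{k-1}\|\leq2K\delta$. Put $r_k=\|\hat x_k-z_k\|$. Apply the strong convexity of $\psi_k$ at $(1-\gamma_k)\hat x_{k-1}+\gamma_kx^*$, use the convexity of $f$, and multiply by $2A_k$:
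\[
2A_k(f(\hat x_k)-f^*)+\|\hat v_k-x^*\|^2+r_k^2/\gamma_k^2\leq2A_{k-1}(f(\hat x_{k-1})-f^*)+\|v'_{k-1}-x^*\|^2.
\]
Hence the numbers $D_k\geq0$ defined by
\[
D_k^2=2A_k(f(\hat x_k)-f^*)+\|\hat v_k-x^*\|^2+\sum_{i\leq k}r_i^2/\gamma_i^2
\]
satisfy $D_k\leq D_{k-1}+3K\delta$, and so $D_k\leq2D$. This proves the bound on $f(\hat x_k)$ and gives $r_k\leq2D$. The point $z_k$ is a convex combination of $v_0,\dots,v_{k-1}$, which lie within $3D$ of $x^*$. Since the proximal map is nonexpansive, $\|\hat x_k-x^*\|\leq3D$.

Now consider the inner loop. Let $\hat y$ minimize $\varphi_j$, and put
\[
t=\|\hat y-y_j\|,\qquad\vartheta=(t/\rho_k)^{d-2},\qquad e_j=\|y_j-\hat x_k\|.
\]
Then $\nabla\psi_k(\hat y)=\lambda_k\vartheta(y_j-\hat y)$, and strong convexity gives
\begin{equation}
\vartheta\la y_j-\hat y,\hat y-\hat x_k\ra\geq\|\hat y-\hat x_k\|^2.
\label{eq:fejer}
\end{equation}
At termination $t\leq\delta/2\leq\rho_k$. So $\|\hat y-\hat x_k\|\leq t$, and $\|x_k-\hat x_k\|\leq\delta$.

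If $t>0$, then (\ref{eq:fejer}) also gives $e_j^2\geq t^2+(1+2/\vartheta)\|\hat y-\hat x_k\|^2$. If $e_j<\delta/20$, then $t\leq e_j$ and the loop stops. Otherwise there are two cases:
\begin{itemize}
\item If $t<\rho_k$, then $e_{j+1}\leq e_j/\sqrt3+\delta/100\leq0.8e_j$.
\item If $t\geq\rho_k$, then $e_{j+1}^2\leq e_j^2-\rho_k^2/2$, because $e_j\leq2D$ and $D\delta\leq\rho_k^2/4$.
\end{itemize}
Thus $e_j$ stays below $2D$, and the loop has at most $2r_k^2/\rho_k^2+C\ln(D/\delta)$ iterations. Sum over $k$ and use $\sum_kr_k^2/\gamma_k^2\leq4D^2$.
\end{proof}

We first use Algorithm 3 in place of the fast gradient method. This spends more Hessians but fewer calls in total.

\begin{theorem}\label{thm:total}
Under the assumptions of Theorem \ref{thm:basic}, accuracy $\epsilon$ can be reached with probability at least $1-\alpha$ using $\Ot\big(n^{\frac{2(d-2)}{5d}}\big)$ calls of the second-order oracle.
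\end{theorem}

\begin{proof}
Replace Step 2 of Algorithm 2 by Algorithm 3 for $f=\varphi$, started at $x$. Change variables so that $B=I$, and take
\[
K=\lceil C_3(\mathcal R/r)^{4/5}\rceil,\quad D=2\mathcal R,\quad A_k=\frac{\mathcal R^2}{\Delta}\Big(1-\frac4K\Big)^{-k},\quad\rho_k=\rho=DK^{-3/2},
\]
with $C_3\geq8$ and $\delta=\min\{D/(4K^3),cr\}$. Then $54A_0\leq A_K\leq2^8A_0$. By Lemma \ref{lem:acc}, $\varphi(\hat x_K)-\varphi^*\leq\Delta/4$. By (\ref{eq:local}), $\varphi(x_K)-\varphi^*\leq\Delta/2$ if $c$ is small. There are $\Ot(K)$ auxiliary problems, and $K=\Ot(n^{2(d-2)/(5d)})$. It remains to solve each of them with $\Ot(1)$ calls.

We use a monotone inner method started at $y_j$, so that $\varphi(y_j)\leq\psi_k(y_j)\leq\varphi(z_k)$. Also $\varphi(\hat x_k)-\varphi^*\leq8\Delta$, and $z_{k+1}=x_k+(1-4/K)(x_k-x_{k-1})$. Hence Lemma \ref{lem:poly} and (\ref{eq:inner}) give $b(y_j-x^*)\leq C\Delta$, with $C$ independent of $C_3$.

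Let $\|u\|=\|h\|=r$. By (\ref{eq:local}) and (\ref{eq:scale}), the nonnegative polynomial $\pi(t)=\nabla^2P(y_j+tu)[h]^2$ is at most $C\Delta$ on $[-1,1]$. So its coefficients are at most $C\Delta$ in absolute value. The inequalities $\pi(\pm2t)\geq0$ bound its linear term and yield
\[
|\pi(t)-\pi(0)|\leq\tfrac12\pi(0)+C\Delta(t^2+t^{d-2}).
\]
For large $C_3$, the ratio $\lambda_kr^4/(\Delta\rho^2)$ exceeds any prescribed constant, and $\rho\leq r$. Therefore, for every $g\in\R^n$,
\[
\pm\left(\nabla^2P(y_j+g)-\nabla^2P(y_j)\right)\preceq\tfrac12\nabla^2P(y_j)+\tfrac{\lambda_k}4\left(1+(\|g\|/\rho)^{d-2}\right)I.
\]
Together with (\ref{eq:class}), this gives $\frac18\nabla^2\chi\preceq\nabla^2\varphi_j\preceq6\nabla^2\chi$, where
\[
\chi(y)=\tfrac12\nabla^2\varphi(y_j)[y-y_j]^2+\tfrac{\lambda_k}2\|y-y_j\|^2+\tfrac{\lambda_k}{d\rho^{d-2}}\|y-y_j\|^d.
\]
This is the relative smoothness exploited for third-order models in \cite{GN,N1}. By \cite[Theorem 3.1]{LFN}, the Bregman gradient method with scaling function $\chi$ is monotone. After $i$ iterations its error in $\varphi_j$ is at most $C(47/48)^i\chi(\hat y)$, where $\hat y$ minimizes $\varphi_j$. Since $\|\hat y-y_j\|\leq2D$, the ratio $\chi(\hat y)/(\lambda_k\delta^2)$ is polynomially bounded in $\mathcal R$. By strong convexity, one Hessian and $\Ot(1)$ gradients therefore give the accuracy required in Step 1.1.
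\end{proof}

We now turn to a convex function $f$ such that, for some $p\geq4$,
\begin{equation}
\|D^pf(x)-D^pf(y)\|\leq L\|x-y\|\quad\text{for all }x,y.
\label{eq:lip}
\end{equation}
No Lipschitz condition is imposed on derivatives of lower order.

\begin{theorem}\label{thm:p}
Suppose that $f$ is convex and satisfies (\ref{eq:lip}), that $\|x_0-x^*\|\leq R$, and that $f(x)-f^*\leq V$ for $\|x-x_0\|\leq7R$. Put
\[
d=2\lfloor p/2\rfloor+2,\qquad\Lambda=\ln\left(2+n+\frac{n(V+LR^{p+1})}{\epsilon\alpha}\right).
\]
Given $L$, $R$ and $V$, a point $x$ with $f(x)-f^*\leq\epsilon$ can be found with probability at least $1-\alpha$ at either of the following costs, with $K_p$ as in (\ref{eq:Kp}):
\begin{itemize}
\item[(a)] $\Ot(K_p)$ Hessians, and $\Ot\big(n^{\frac12-\frac1d}K_p\big)$ gradients and function values;
\item[(b)] $\Ot\big(n^{\frac{2(d-2)}{5d}}K_p\big)$ calls of the second-order oracle.
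\end{itemize}
\end{theorem}

\begin{proof}
We may assume $\epsilon<V$. Increasing $L$ if necessary, we may also assume $LR^{p+1}\geq\epsilon$. Put $\nu=(3p+1)/2$, and run Algorithm 3 with $D=R$ and
\[
A_k=\frac{k^\nu}{2\nu^2LR^{p-1}},\qquad\rho_k=Rk^{-3/2},\qquad\delta=\min\Big\{\frac R{4K^3},\frac{\epsilon R}{2V}\Big\}.
\]
Let $K\leq CK_p$ be the least integer with $2R^2/A_K\leq\epsilon/2$. We have $1/k\leq\gamma_k\leq\nu/k$, and hence $\lambda_k\geq2L\rho_k^{p-1}$. The function $f$ is $V/R$-Lipschitz within distance $5R$ of $x^*$. So Lemma \ref{lem:acc} gives $f(x_K)-f^*\leq\epsilon$ after $\Ot(K)$ auxiliary problems.

Let us show that each $\varphi_j$ satisfies (\ref{eq:class}). Let $P$ be obtained from (\ref{eq:aux}) by replacing $f$ with its Taylor polynomial of order $p$ at $y_j$. It is a polynomial of degree $d$. For $t=\|y-y_j\|$, condition (\ref{eq:lip}) and $d-2\geq p-1$ give
\[
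\|\nabla^2P(y)-\nabla^2\varphi_j(y)\|\leq Lt^{p-1}\leq\tfrac12\lambda_k\left(1+(t/\rho_k)^{d-2}\right).
\]
Convexity of $f$ gives $\nabla^2\varphi_j(y)\succeq\lambda_k(1+(t/\rho_k)^{d-2})I$. Thus $\frac12\nabla^2\varphi_j\preceq\nabla^2P\preceq\frac32\nabla^2\varphi_j$. So $P$ is convex and (\ref{eq:class}) holds. The polynomial $P$ is never computed.

It remains to supply the data (\ref{eq:data}), with $y_j$ as the starting point. On the ball of radius $R$ around $y_j$,
\[
\varphi_j-\min\varphi_j\leq V':=V+C\lambda_kR^2K^{3d/2}.
\]
By strong convexity, the level set of $y_j$ lies within $R'=2\sqrt{2V'/\lambda_k}$ of $y_j$. By Lemma \ref{lem:poly}, $\varphi_j-\min\varphi_j\leq CV'(1+R'/R)^d$ on the ball of radius $R'$. Accuracy $\frac12\lambda_k(\delta/100)^2$ in $\varphi_j$ suffices for Step 1.1. The logarithm of the ratio of these two quantities is at most $C\Lambda$. Apply Theorem \ref{thm:basic} for (a) or Theorem \ref{thm:total} for (b), dividing $\alpha$ among the auxiliary problems.
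\end{proof}

\begin{remark}
For $p=5$, part (b) gives $\Ot(n^{4/15}\epsilon^{-1/8})$ calls. In general, both parts use a number of calls sublinear in $n$ when $K_p\leq\sqrt n$. When the stated number of calls exceeds $n$, cutting-plane methods are preferable.
\end{remark}

\section{Lower Complexity Bounds}

\begin{theorem}\label{thm:low}
Let $d\geq4$ be even. Consider a method that makes fewer than $K$ calls of the second-order oracle and returns a point $\bar x$. Suppose that either
\begin{itemize}
\item[(a)] the method is deterministic and $K\leq n/10$, or
\item[(b)] the method is randomized and $K\leq c\,n^{\frac{d-3}{3d+2}}$.
\end{itemize}
Then there is a convex polynomial $f$ of degree $d$ such that
\begin{equation}
f(\bar x)-f^*\geq\tfrac12\left(f(0)-f^*\right)\geq2K,
\label{eq:fail}
\end{equation}
with probability at least $3/4$ in case (b). Moreover, $\|D^df\|\leq C$, and $f(x)\leq f(0)$ implies $\|x\|\leq CK^{3/2}$.
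\end{theorem}

We identify forms of degree $d$ with symmetric tensors, equipped with the Frobenius inner product. The Hessians of a form $Z$ at points $x_1,\dots,x_k$ are determined by the projection of $Z$ onto
\begin{equation}
W=\mathrm{span}\left\{\mathrm{sym}\big(x_i^{\otimes(d-2)}\otimes Y\big):\ i\leq k,\ Y\in\R^{n\times n}\right\}.
\label{eq:W}
\end{equation}
By Euler's identity, so are its values and gradients there. The next lemma shows that a random power of a linear form has a small projection onto $W$, however close the points $x_i$ are to each other.

\begin{lemma}\label{lem:proj}
If $k^2\leq n$ and $a=\xi/\sqrt n$, then $\E\|\Pi_Wa^{\otimes d}\|_F^2\leq Ck^2n^{2-d}$, where $\Pi_W$ is the orthogonal projector onto $W$.
\end{lemma}

\begin{proof}
First let $U$ be spanned by $\varrho$ symmetrizations of rank-one tensors of order $m\leq d$. We claim that
\begin{equation}
\E\|\Pi_U\xi^{\otimes m}\|_F^2\leq C\varrho^2.
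\label{eq:rank}
\end{equation}
Let $Z\in U$ have unit norm. The Hermite expansion gives $\E\la Z,\xi^{\otimes m}\ra^2\leq C\sum_i\|\tr^iZ\|_F^2$, where $\tr^i$ contracts $i$ pairs of indices. Arrange $Z$ as a matrix whose rows are indexed by one index from each contracted pair. This matrix has rank at most $C\varrho$, so its nuclear norm is at most $C\sqrt\varrho$. The nuclear norm bounds $\|\tr^iZ\|_F$, as one checks on matrices of rank one. Summing over an orthonormal basis of $U$ proves (\ref{eq:rank}).

Let $\mathcal E=\mathrm{span}\{x_1,\dots,x_k\}$, and split $a=a'+a''$ along $\mathcal E\oplus\mathcal E^\perp$. Decompose $Y$ in (\ref{eq:W}) by its number $j\in\{0,1,2\}$ of indices in $\mathcal E^\perp$. Then $W$ is the orthogonal sum of the spaces $\mathrm{sym}(U_j\otimes(\mathcal E^\perp)^{\otimes j})$. Here $U_j$ is a space of tensors of order $d-j$ on $\mathcal E$, spanned by at most $k^{3-j}$ symmetrized rank-one tensors. Consequently,
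\[
\|\Pi_Wa^{\otimes d}\|_F^2=\sum_{j=0}^2\binom dj\|\Pi_{U_j}(a')^{\otimes(d-j)}\|_F^2\,\|a''\|^{2j}.
\]
The vectors $a'$ and $a''$ are independent. By (\ref{eq:rank}), the expectation is at most $C\sum_{j=0}^2k^{6-2j}n^{j-d}\leq Ck^2n^{2-d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}]
Put $m=8K$ and $\delta=2^{-d-3}m^{1-3d/2}$. Given vectors $u_1,\dots,u_{m+1}$ and a form $G$ of degree $d$, let $a_i=u_i-u_{i+1}$ and
\[
f(x)=\frac1d\sum_{i=1}^m\la a_i,x\ra^d+\delta\|x\|^d+G(x)-\la u_1,x\ra.
\]
Call the data \emph{regular} if $\|G\|\leq\delta/d$ and the matrix with columns $u_i$ has all singular values in $[\frac12,2]$.

\emph{Properties of regular instances.} The form $\delta\|x\|^d+G(x)$ is convex and lies between $\frac\delta2\|x\|^d$ and $2\delta\|x\|^d$. So $f$ is convex, and $\|D^df\|\leq C$. There is a point of norm at most $2m^{3/2}$ with $\la u_i,x\ra=m+1-i$ for all $i$. Evaluating $f$ there gives
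\[
f^*\leq m/d+m/4-m\leq-4K.
\]
Since $t^d/d-t\geq-1$ for all $t$, telescoping $\la u_1,x\ra$ gives
\begin{equation}
f(x)\geq-(j-1)-\la u_j,x\ra+\tfrac\delta2\|x\|^d\qquad\text{for }j=1,\dots,m+1.
\label{eq:tel}
\end{equation}
For some $j$ we have $\la u_j,x\ra\leq2\|x\|/\sqrt m$. Hence $f(x)\leq0=f(0)$ implies $\|x\|\leq Cm^{3/2}$. To prove (\ref{eq:fail}), it now suffices to show that $f(\bar x)\geq-2K$. Denote the queries by $x_1,\dots,x_{K-1}$, and put $x_K=\bar x$.

\emph{Case (a).} This is the classical resisting oracle. Take $G=0$ and orthonormal $u_i$. Choose $u_{k+1}$ after seeing $x_k$, orthogonal to $x_1,\dots,x_k$. Choose the vectors after $u_{K+1}$ orthogonal to all of $x_1,\dots,x_K$. This is possible because $n\geq9K+1$. The terms with $i>k$ vanish at $x_k$ together with their gradients and Hessians, so the answers are consistent. Then (\ref{eq:tel}) with $j=K+1$ gives $f(\bar x)\geq-K$.

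\emph{Case (b).} Let the $u_i$ be independent $N(0,I/n)$ vectors. Let $G$ be an independent Gaussian symmetric tensor with covariance $\sigma^2I$, where $\sigma=c_2\delta/\sqrt n$. For small $c$ we have $n\geq Cm^3$ with $C$ as large as needed. For small $c_2$, the usual net bounds for Gaussian matrices and tensors show that the data are regular with probability at least $0.98$. Fix the random seed of the method, and extend the method arbitrarily to irregular instances.

Let $\Pi_k$ project onto the space (\ref{eq:W}) of the first $k$ queries, with $\Pi_0=0$. The answers are determined by $u_1$ and the increments
\[
(\Pi_k-\Pi_{k-1})\Big(G+\frac1d\sum_{i=1}^ma_i^{\otimes d}\Big),\qquad k=1,\dots,K-1.
\]
Given the $u_i$ and the earlier increments, the $k$th increment is Gaussian on the range of $\Pi_k-\Pi_{k-1}$, with covariance $\sigma^2I$.

Define an \emph{ideal} process by the same rule, but with the sum in the $k$th increment restricted to $i\leq k$. In the ideal process, $x_k$ and $\Pi_k$ are independent of $(u_j)_{j>k}$. In particular, $a_i$ is independent of $\Pi_{\min\{i,K\}-1}$. Consider the joint law of the $u_i$ and the increments. By the chain rule, the Cauchy--Schwarz inequality and Lemma \ref{lem:proj}, the Kullback--Leibler divergence of the ideal law from the true one is at most
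\begin{align*}
\frac1{2\sigma^2}\sum_{k<K}\E\Big\|(\Pi_k-\Pi_{k-1})\sum_{i>k}a_i^{\otimes d}\Big\|_F^2
&\leq\frac m{2\sigma^2}\sum_{i=1}^m\E\big\|\Pi_{\min\{i,K\}-1}\,a_i^{\otimes d}\big\|_F^2\\
&\leq\frac{Cm^2K^2n^{2-d}}{\sigma^2}\leq CK^{3d+2}n^{3-d}.
\end{align*}
The expectations refer to the ideal process. For small $c$, the right side is at most $0.01$.

In the ideal process, the event $|\la u_{K+1},\bar x\ra|\leq3\|\bar x\|/\sqrt n$ has probability at least $0.99$. By Pinsker's inequality, its true probability is at least $0.91$. Since $\delta n^{d/2}$ is large, $\frac\delta2t^d-3t/\sqrt n\geq-1$ for all $t\geq0$. So on this event, for regular data, (\ref{eq:tel}) gives $f(\bar x)\geq-K-1\geq-2K$.

Thus, with probability at least $0.89$, the data are regular and (\ref{eq:fail}) holds. Averaging over the seed produces a fixed regular instance on which (\ref{eq:fail}) has probability at least $3/4$.
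\end{proof}

These instances satisfy (\ref{eq:data}) with $x_0=0$ and with $R$ and $V$ polynomial in $K$ and known in advance. So Theorems \ref{thm:total} and \ref{thm:low} can be compared directly.

\begin{corollary}
For convex polynomials of degree $d$, the number of second-order calls needed to halve the initial gap is at least $cn$ for deterministic methods. For randomized methods and $V/\epsilon$ polynomial in $n$, it lies between $c\,n^{\frac{d-3}{3d+2}}$ and $n^{\frac{2(d-2)}{5d}+o(1)}$.
\end{corollary}

\begin{corollary}
For every $p\geq4$, no second-order method has a complexity bound on the class (\ref{eq:lip}) that depends only on $L$, $R$ and $\epsilon$. Moreover, let $n\geq CK^{14}$. For every randomized method making fewer than $K$ calls, there is a convex quartic with $L_3$-Lipschitz third derivative and $\|x^*\|\leq R$ such that
\[
f(\bar x)-f^*\geq c\,L_3R^4/K^5
\]
with probability at least $3/4$.
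\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:low} with $d=4$, where $L_3\leq C$ and $R=CK^{3/2}$. Rescaling gives arbitrary values of $L_3$, $R$ and $\epsilon$. Every quartic satisfies (\ref{eq:lip}) with $L=0$ for all $p\geq4$.
\end{proof}

\section{Conclusion}

Order three is the last order of smoothness that second-order methods can exploit at a cost independent of the dimension. Beyond it, deterministic methods need $\Omega(n)$ calls. With randomization, every order becomes accessible: a tensor step costs $n^{o(1)}$ Hessians and fewer than $\sqrt n$ gradients, up to logarithmic factors.

The exact exponent of $n$ remains open. For large $d$, our bounds place it between $1/3-\mathcal O(1/d)$ and $2/5$. We have not treated composite objectives or unknown Lipschitz constants. The factors hidden in $\Ot$ grow quickly with $d$, and we make no claim about practical performance.

\begin{thebibliography}{99}\small
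\bibitem{AKPS} D. Adil, R. Kyng, R. Peng, S. Sachdeva. Iterative refinement for $\ell_p$-norm regression. SODA, 2019.
\bibitem{AN} M. Ahookhosh, Yu. Nesterov. High-order methods beyond the classical complexity bounds: inexact high-order proximal-point methods. Math. Program. 208, 2024.
\bibitem{ASS} Y. Arjevani, O. Shamir, R. Shiff. Oracle complexity of second-order methods for smooth convex optimization. Math. Program. 178, 2019.
\bibitem{BT} A. Beck, M. Teboulle. A fast iterative shrinkage-thresholding algorithm for linear inverse problems. SIAM J. Imaging Sci. 2, 2009.
\bibitem{BUL} B. Bullins. Fast minimization of structured convex quartics. arXiv:1812.10349.
\bibitem{CHJJS} Y. Carmon, D. Hausler, A. Jambulapati, Y. Jin, A. Sidford. Optimal and adaptive Monteiro--Svaiter acceleration. NeurIPS, 2022.
\bibitem{CB} E. Challis, D. Barber. Gaussian Kullback--Leibler approximate inference. J. Mach. Learn. Res. 14, 2013.
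\bibitem{CP} M. B. Cohen, R. Peng. $\ell_p$ row sampling by Lewis weights. STOC, 2015.
\bibitem{DG} N. Doikov, G. N. Grapiglia. On the complexity of lower-order implementations of higher-order methods. arXiv:2510.07992.
\bibitem{ELD} R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. Geom. Funct. Anal. 23, 2013.
\bibitem{GKNS} A. Garg, R. Kothari, P. Netrapalli, S. Sherif. Near-optimal lower bounds for convex optimization for all orders of smoothness. NeurIPS, 2021.
\bibitem{GN} G. N. Grapiglia, Yu. Nesterov. Adaptive third-order methods for composite convex optimization. SIAM J. Optim. 33, 2023.
\bibitem{HZ} C. He, S. Zhang. Proximal point Newton methods for nonconvex optimization. arXiv:2610.36256.
\bibitem{JLS} A. Jambulapati, Y. P. Liu, A. Sidford. Improved iteration complexities for overconstrained $p$-norm regression. STOC, 2022.
\bibitem{JLSW} H. Jiang, Y. T. Lee, Z. Song, S. C. Wong. An improved cutting plane method for convex optimization, convex-concave games, and its applications. STOC, 2020.
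\bibitem{KAM} D. Kamzolov, A. Gasnikov. Near-optimal hyperfast second-order method for convex optimization and its sliding. arXiv:2002.09050.
\bibitem{KG} D. Kovalev, A. Gasnikov. The first optimal acceleration of high-order methods in smooth convex optimization. NeurIPS, 2022.
\bibitem{LEW} D. R. Lewis. Finite dimensional subspaces of $L_p$. Studia Math. 63, 1978.
\bibitem{LFN} H. Lu, R. M. Freund, Yu. Nesterov. Relatively smooth convex optimization by first-order methods, and applications. SIAM J. Optim. 28, 2018.
\bibitem{MS} R. D. C. Monteiro, B. F. Svaiter. An accelerated hybrid proximal extragradient method for convex optimization and its implications to second-order methods. SIAM J. Optim. 23, 2013.
\bibitem{N1} Yu. Nesterov. Implementable tensor methods in unconstrained convex optimization. Math. Program. 186, 2021.
\bibitem{N2} Yu. Nesterov. Superfast second-order methods for unconstrained convex optimization. J. Optim. Theory Appl. 191, 2021.
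\bibitem{N3} Yu. Nesterov. Quartic regularity. arXiv:2201.04852.
\bibitem{RM} E. Richard, A. Montanari. A statistical model for tensor PCA. NeurIPS, 2014.
\bibitem{SSW} L. Slot, D. Steurer, M. Wiedmer. Hesse's redemption: efficient convex polynomial programming. arXiv preprint, 2025.
\bibitem{TRO} J. A. Tropp. The expected norm of a sum of independent random matrices: an elementary approach. High Dimensional Probability VII, 2016.
\end{thebibliography}

\end{document}
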